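\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\lga}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Semistability of subgroups of hyperbolic groups]{Semistability at infinity of finitely presented subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every finitely presented subgroup of a virtually torsion-free hyperbolic group is semistable at each end. No quasiconvexity is assumed, and the subgroup need not be hyperbolic or of type $F_3$. The same holds for finitely presented fundamental groups of complete manifolds of pinched negative curvature without parabolics, whether or not they are geometrically finite. Hence $H^2(G;\Z G)$ is free abelian for these groups, and the $1$-ended ones are classified up to proper $2$-equivalence by their fundamental pro-group. The proof rests on a general theorem: if a $1$-ended non-amenable finitely presented group with property A is not semistable, then its Cayley complex carries an invariant measure on area-minimizing walls with at most two ends. We also deduce that a finitely presented group with property A, for instance a linear one, is semistable whenever zero is not in the spectrum of its Laplacian on $\ell^2$ $1$-cochains.
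\end{abstract}

\maketitle

\section{Introduction}

C\'ardenas, Lasheras, Quintero and Roy \cite{CLQR} proposed to classify finitely presented groups up to \emph{proper $2$-equivalence}, that is, by the proper $1$-type of their Cayley complexes. They showed that a $1$-ended group is determined in this sense by its fundamental pro-group, and that the $1$-ended properly $3$-realizable groups fall into three classes. Both results assume that the groups are semistable at infinity. Whether every finitely presented group is semistable has been open for more than forty years (see \cite{Geo,Man}). This problem stands in the way of the question asked in \cite{CLQR} of which proper $1$-types come from groups.

We recall the definition. Let $G$ act freely and cocompactly on a simply connected complex $X$. Then $G$ is \emph{semistable at each end} (\emph{at infinity}, if $G$ is $1$-ended) if any two proper rays in $X$ converging to the same end are properly homotopic. In the $1$-ended case, take a cofinal sequence $U_0\supset U_1\supset\cdots$ of connected neighborhoods of infinity, with base points on a proper ray. Semistability then says that, for each $m$, the images of $\pi_1(U_n)$ in $\pi_1(U_m)$ are eventually constant \cite{Geo}.

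Hyperbolic groups are semistable, by work of Bestvina and Mess \cite{BM}, Bowditch \cite{Bow} and Swarup \cite{Swa}, and this has been extended to many relatively hyperbolic groups \cite{MS,HR}. These proofs depend on the local connectivity of a boundary which records the topology at infinity of the group. They do not apply to an arbitrary finitely presented subgroup of a hyperbolic group. Such a subgroup can be distorted, it can fail to be of type $F_3$ \cite{Bra}, it can be of type $F_n$ and not $F_{n+1}$ for any $n\geq 2$ \cite{LP}, and it can be of finite type without being hyperbolic \cite{IMM}. In this paper we give a method which needs no boundary for the subgroup. It applies to the following class.

\begin{definition}\label{cuspfree}
A group $G$ is \emph{cusp-free} if it acts properly by isometries on a proper geodesic Gromov hyperbolic space $Z$ such that
\begin{enumerate}[(a)]
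\item $Z$ is quasi-isometric to a graph of bounded degree;
\item the stabilizer of each point of $\partial Z$ is finite or has a finite index subgroup generated by a loxodromic element.
\end{enumerate}
\end{definition}

Hyperbolic groups are cusp-free, and the property passes to all subgroups. The fundamental group of a complete Riemannian manifold of pinched negative curvature is cusp-free if it contains no parabolic elements.

Our main result (Theorem \ref{main}) is that \emph{a finitely presented cusp-free group which is virtually without $2$-torsion is semistable at each end}. The torsion hypothesis is used only to quote strong accessibility \cite{LT}. It is not needed for $1$-ended groups which do not split over a $2$-ended subgroup. We do not settle the semistability problem for all finitely presented groups.

The first half of the proof uses no hyperbolicity. If $G$ is not semistable, then a fixed neighborhood of infinity has covering spaces with sections that exist only very far out. In \S 2 we cut these sections off as cheaply as possible. In \S 3 we look at the cuts from a random edge and pass to a limit. When $G$ is non-amenable and has Yu's property A, this gives an invariant measure on minimal walls of $X$ with one or two ends (Theorem \ref{measure}). In \S 4 we deduce a criterion for semistability in terms of $\ell^p$-cohomology. In \S 5 we show that, for a cusp-free group, such a measure forces a splitting over a $2$-ended subgroup.

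Several ingredients are borrowed. Minimal cuts and their uncrossing go back to the work of Stallings and Dunwoody on ends (see \cite{Dun}). Limits from a random root and mass transport are used as in \cite{BS,AL}, and one counting argument is that of Burton and Keane \cite{BK}. Actions on $\R$-trees also appear in \cite{Bow,Swa}, where they come from cut points of the boundary. The final induction along a hierarchy follows Hruska and Ruane \cite{HR}.

\section{Minimal cuts in covering spaces}\label{cuts}

For a finitely presented group $G$, we write $X$ for a simply connected simplicial $2$-complex on which $G$ acts freely, simplicially and cocompactly. Sets of simplices are identified with cochains mod $2$, so $+$ means symmetric difference and $\delta$ is the coboundary mod $2$. Thus, if $A$ is a set of vertices, $\delta A$ is the set of edges with exactly one endpoint in $A$. Two edges are \emph{adjacent} if they lie in a common triangle. This makes any set of edges into a graph of bounded degree. If $G$ is $1$-ended, every finite $1$-cocycle of $X$ is $\delta F$ for a finite set $F$.

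\emph{In this section and the next, $G$ is $1$-ended, non-amenable and not semistable at infinity.} Choose connected full subcomplexes $U=U_0\supset U_1\supset\cdots$ of $X$ with empty intersection, each containing all but finitely many simplices. Choose a proper edge ray $r$ with $r[t_n,\infty)\subset U_n$, and let $H_n$ be the image of $\pi_1(U_n,r(t_n))$ in $\pi_1(U,r(t_0))$. After dropping initial terms, we may assume that the decreasing sequence $(H_n)$ is not eventually constant.

Let $Y_n\lga U$ be the pointed covering space corresponding to $H_n$, and let $\widetilde r$ be the lift of $r|[t_0,\infty)$ at the base point. There is a section $s_n:U_n\lga Y_n$ with $s_n(r(t))=\widetilde r(t)$ for $t\geq t_n$.

For an edge $e$ of $X$, let $N_\rho(e)$ be the full subcomplex on the vertices at distance at most $\rho$ from $e$. We call $e$ \emph{$\rho$-good} if $N_\rho(e)\subset U$ and every loop of $N_\rho(e)$ is null-homotopic in $U$. In that case $N_\rho(e)$ lifts isomorphically to $Y_n$ through any lift of $e$.

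\begin{lemma}\label{basic}
\begin{enumerate}[(a)]
\item Fix $m$. For all large $n$, no section $U_m\lga Y_n$ agrees with $s_n$ outside a finite subcomplex.
\item For each $\rho$, all but finitely many edges of $X$ are $\rho$-good.
\item There is a constant $C_0$, independent of $n$, such that $|F|\leq C_0|\delta F|$ for every finite set $F$ of vertices of $Y_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By uniqueness of path lifting, such a section sends $r(t_m)$ to $\widetilde r(t_m)$. Hence $H_m\leq H_n$, which is false for large $n$.

(b) Since $X$ is simply connected and the action is cocompact, there is $\rho'$ such that, for every $e$, all loops of $N_\rho(e)$ are null-homotopic in $N_{\rho'}(e)$.

(c) Such an inequality holds in $X$, by non-amenability. It also holds in $U$, since $U$ omits only finitely many edges and every non-empty finite set has non-empty coboundary in $U$. Given $F\subset Y_n$, let $f(x)$ be the number of points of $F$ over $x$. Then $|\delta F|\geq\sum|f(x)-f(x')|$, where the sum is over the edges $xx'$ of $U$. Now apply the inequality for $U$ to the sets $\{f\geq j\}$, $j\geq1$, and add.
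\end{proof}

A set of vertices of $Y_n$ is \emph{admissible} if it differs by a finite set from the vertex set of $s_n(U_n)$. Admissible sets have finite coboundary. Let $\kappa_n$ be the least value of $|\delta A|$ among them, and call $A$ a \emph{minimizer} if it attains this value. Since
\[
|\delta(A\cap A')|+|\delta(A\cup A')|\leq|\delta A|+|\delta A'|,
\]
minimizers are closed under intersection and union. By Lemma \ref{basic}(c), two minimizers differ in at most $2C_0\kappa_n$ vertices. Hence there are a smallest minimizer $A_n$ and a largest minimizer $\widehat A_n$.

\begin{proposition}\label{minimizer}
\begin{enumerate}[(a)]
\item The set $A_n$ has at most one point in each fiber. Consequently, at most two edges of $\delta A_n$ lie over any edge of $X$.
\item Every finite set $F$ of vertices of $Y_n$ satisfies $|\delta F\cap\delta A_n|\leq\frac12|\delta F|$. If equality holds, then $F\subset\widehat A_n-A_n$.
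\item Each $e\in\delta A_n$ is the first edge of a path which starts in $A_n$, does not return to $A_n$, and ends outside $\widehat A_n$. These paths can be chosen with total length at most $C_1\kappa_n$, where $C_1$ is independent of $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For a finite set $P$, let $u_P$ be the uniform probability vector on $P$, and put $u_\emptyset=0$. We claim that
\begin{equation}\label{uniform}
\|u_P-u_Q\|_1\leq|P+Q|.
\end{equation}
This is clear if one of the sets is empty. If $1\leq|P|\leq|Q|$, the left side is $2|Q-P|/|Q|$. This is at most $|Q-P|$ when $|Q|\geq2$, and it equals $|P+Q|$ when $|Q|=1$.

Define a function $f$ on the vertices of $Y_n$ by letting its restriction to each fiber be $u_P$, where $P$ is the intersection of that fiber with $A_n$. The lifts of an edge of $U$ identify the fibers over its endpoints. So (\ref{uniform}) gives
\[
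\int_0^1|\delta\{f>t\}|\,dt=\sum_{\text{edges }yy'}|f(y)-f(y')|\leq\kappa_n.
\]
Every set $\{f>t\}$ with $0<t<1$ is admissible, so almost all of them are minimizers. For $\frac12<t<1$, this set consists of the points of $A_n$ which are alone in their fiber. As $A_n$ is the smallest minimizer, it equals this set.

(b) We have $|\delta(A_n+F)|=\kappa_n+|\delta F|-2|\delta F\cap\delta A_n|$, which gives the inequality. In the case of equality, $A_n+F$ is a minimizer and so lies between $A_n$ and $\widehat A_n$.

(c) Collapse $A_n$ to one vertex and the complement of $\widehat A_n$ to another, and discard loops. The resulting graph has at most $C_1\kappa_n$ edges, since $|\widehat A_n-A_n|\leq2C_0\kappa_n$. Every cut between the two new vertices has at least $\kappa_n$ edges. By Menger's theorem, they are joined by $\kappa_n$ edge-disjoint simple paths. The first edges of these paths exhaust $\delta A_n$.
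\end{proof}

\begin{lemma}\label{large}
The numbers $\kappa_n$ tend to infinity.
\end{lemma}

\begin{proof}
Suppose that $\kappa_n\leq\kappa$ for infinitely many $n$. There are finitely many $G$-orbits of connected $1$-cocycles of $X$ with at most $\kappa$ edges, and each such cocycle is $\delta F$ for a finite set $F$. Choose $\rho>\kappa+2$ so that $F\subset N_{\rho-2}(e)$ for every such $F$ and every $e\in\delta F$.

Let $\kappa_n\leq\kappa$, and suppose that a component $D$ of $\delta A_n$ has an edge over a $\rho$-good edge $e$. Then $D$ lies in a lift of $N_{\rho-2}(e)$ and is the lift of one of the cocycles $\delta F$ above. Hence $D=\delta\widetilde F$ for a lift $\widetilde F$ of $F$, contrary to Proposition \ref{minimizer}(b).

By Lemma \ref{basic}(b), there is therefore an $m$, independent of $n$, such that no edge of $\delta A_n$ lies over $U_m$. The part of $A_n$ over $U_m$ then spans a covering space of $U_m$ which agrees with the image of $s_n$ near infinity. This covering has one sheet, which contradicts Lemma \ref{basic}(a) for large $n$.
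\end{proof}

\section{Minimal walls. An invariant measure}\label{walls}

\begin{definition}
A \emph{wall} is a non-empty connected $1$-cocycle $W$ of $X$. Thus $W=\delta h$ for a set of vertices $h$, and we call $h$ and its complement the \emph{sides} of $W$. The \emph{ends} of $W$ are those of its adjacency graph. The wall is \emph{minimal} if
\begin{equation}\label{minimal}
|\delta F\cap W|\leq\tfrac12|\delta F|
\end{equation}
for every finite set of vertices $F$. A vertex $x$ is an \emph{anchor} of a minimal wall if (\ref{minimal}) is strict whenever $x\in F$.
\end{definition}

A finite wall is of the form $\delta F$, so minimal walls are infinite. Anchors will be used through the following observation.

\begin{lemma}\label{corner}
Let $h$ and $h'$ be sides of minimal walls $W$ and $W'$. If $h\cap h'$ is finite, then it contains no anchor of either wall.
\end{lemma}

\begin{proof}
For $F=h\cap h'$ we have $\delta F\subset W\cup W'$. So equality holds in (\ref{minimal}) for both walls.
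\end{proof}

We regard the set of walls as a Borel subset of the compact space of all sets of edges of $X$.

\begin{theorem}\label{measure}
Let $G$ be a $1$-ended non-amenable finitely presented group with property A which is not semistable at infinity. Then there is a non-zero $G$-invariant Borel measure $\mu$ on the set of walls of $X$ such that
\begin{enumerate}[(a)]
\item the set of walls containing a given edge has finite measure;
\item almost every wall is minimal and has an anchor on each side;
\item almost every wall has one or two ends.
\end{enumerate}
Moreover, for every $\varepsilon>0$, some minimal wall has a finite non-empty subset $P$ with $|\delta P|\leq\varepsilon|P|$.
\end{theorem}

\begin{proof}
Let $E_0$ be a set of representatives for the $G$-orbits of edges of $X$. We call the elements of $\delta A_n$ \emph{roots}. By Lemma \ref{basic}(b), Proposition \ref{minimizer}(a) and Lemma \ref{large}, there is a sequence $\rho_n\to\infty$ such that the proportion of roots lying over $\rho_n$-good edges tends to $1$.

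Choose such a root uniformly at random, and write its image in $X$ as $ge_0$ with $e_0\in E_0$. Translation by $g$, followed by the lift through the root, maps $N_{\rho_n}(e_0)$ into $Y_n$. Let $B$ and $\widehat B$ be the preimages of $A_n$ and $\widehat A_n$. The random triple $(e_0,B,\widehat B)$ takes values in a fixed compact metrizable space. After passing to a subsequence, its law converges weakly to a probability measure $\nu$. In the limit we have $e_0\in\delta B$, and we let $W$ be the component of $\delta B$ containing $e_0$. This is a wall.

For $e\in E_0$, restrict $\nu$ to the event $e_0=e$ and let $\nu_e$ be the resulting distribution of $W$. Put $\nu_{ge}=g_*\nu_e$ for $g\in G$. If $e$ and $e'$ are adjacent edges of $X$, then $\nu_e$ and $\nu_{e'}$ agree on the set of walls containing both. Indeed, moving the root across the corresponding triangle of $Y_n$ is a bijection between the two sets of roots concerned, up to $o(\kappa_n)$ exceptions. It follows that, for any two edges $e$ and $e'$, the measures agree on the walls containing a given adjacency path from $e$ to $e'$. There are countably many such paths, so they agree on all walls containing $e$ and $e'$. Hence the $\nu_e$ are the restrictions of a single invariant measure $\mu$, which satisfies (a).

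Proposition \ref{minimizer}(b) passes to the limit for each finite $F$. As $W\subset\delta B$, it shows that almost surely $W$ is minimal and every vertex outside $\widehat B-B$ is an anchor. The path in Proposition \ref{minimizer}(c) has length greater than $\ell$ for a proportion at most $C_1/\ell$ of the roots. So almost surely there is a path from $B$ to the complement of $\widehat B$ which crosses $\delta B$ exactly once, at $e_0$. Its endpoints are anchors on opposite sides of $W$. This proves (b).

We now use property A. It implies uniform local amenability \cite{BNSWW}: for every $\varepsilon>0$ there is $k_0$ such that every finite non-empty set $\Omega$ of edges of $X$ has a subset $P$, with $1\leq|P|\leq k_0$, which is adjacent to at most $\varepsilon|P|$ elements of $\Omega-P$. Delete those elements, set $P$ aside, and repeat. Apply this to the image of $\delta A_n$ in $X$, and take preimages using Proposition \ref{minimizer}(a). We obtain:
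\begin{quote}
For every $\varepsilon>0$ there is $k$ such that, for all $n$, one can delete at most $\varepsilon\kappa_n$ elements of $\delta A_n$ so that each remaining component has at most $k$ elements.
\end{quote}
Call these components \emph{pieces}, and let $\Delta$ bound the degree of the adjacency graph. The sum of $|\delta P|$ over all pieces is at most $\Delta\varepsilon\kappa_n$. So, if $\varepsilon<\frac14$, at least a quarter of the roots lie in a piece with $|\delta P|\leq2\Delta\varepsilon|P|$. Pieces have bounded size, so with positive $\nu$-probability $W$ contains such a set. This proves the last assertion of the theorem.

For (c) we argue as in \cite{BK}. If (c) fails, there are $a$ and $q>0$ such that, with $\nu$-probability greater than $q$, removing the $a$-ball about $e_0$ from the graph $W$ leaves at least three infinite components. Take $\varepsilon$ and $k$ as above, and put $R=k+a+1$. For large $n$, at least $q\kappa_n$ roots have the following property in the graph $\delta A_n$: the complement of their $a$-ball in their $R$-ball has at least three components reaching distance $R$. Among them we can choose at least $q'\kappa_n$ with disjoint $a$-balls, and all but $C\varepsilon\kappa_n$ of these balls lie in pieces. Here $q'>0$ and $C$ depend only on $a$, $q$ and $\Delta$.

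For a piece $P$, let $P^+$ be the union of $P$ and the deleted elements adjacent to it. This set is connected and lies within distance $k$ of each element of $P$. Removing a chosen ball contained in $P$ from $P^+$ therefore leaves at least three components containing deleted elements. Collapse each of these balls to a point, and take a minimal subtree containing $P^+-P$. Each collapsed ball is a vertex of valence at least three in this tree, so there are at most $|P^+-P|$ of them. Summing over the pieces gives $q'-C\varepsilon\leq\Delta\varepsilon$, which is false for small $\varepsilon$.
\end{proof}

We will also need the following standard consequence of mass transport (compare \cite{AL}).

\begin{lemma}\label{marker}
Let $W\mapsto S(W)\subset W$ be a $G$-equivariant Borel assignment. Then $S(W)$ is empty or infinite for $\mu$-almost every $W$.
\end{lemma}

\begin{proof}
Put $m(e,e',W)=1/|S(W)|$ if $S(W)$ is finite, $e\in W$ and $e'\in S(W)$. Put $m(e,e',W)=0$ otherwise. By invariance,
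\[
\sum_{e\in E_0}\sum_{e'}\int m(e,e',W)\,d\mu=\sum_{e'\in E_0}\sum_{e}\int m(e,e',W)\,d\mu.
\]
The left side is finite, by Theorem \ref{measure}(a). Almost every wall is infinite, so the right side would be infinite if $S(W)$ were finite and non-empty on a set of positive measure.
\end{proof}

\section{A criterion in terms of $\ell^p$-cohomology}

Recall that property A holds for groups of finite asymptotic dimension \cite{HiR} and for countable linear groups over any field \cite{GHW}. Let $d$ denote the coboundary on real cochains of $X$.

\begin{theorem}\label{lp}
Let $G$ be an infinite finitely presented group with property A. Suppose that, for some $1\leq p<\infty$, the sequence
\[
\ell^pC^0(X)\stackrel{d}{\lga}\ell^pC^1(X)\stackrel{d}{\lga}\ell^pC^2(X)
\]
is exact and the second map has closed range. Then $G$ is $1$-ended and semistable at infinity.
\end{theorem}

For $p=2$, the Hodge decomposition gives the following.

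\begin{corollary}
Let $G$ be an infinite finitely presented group with property A. If zero is not in the spectrum of $d^*d+dd^*$ on $\ell^2C^1(X)$, then $G$ is $1$-ended and semistable at infinity.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{lp}]
The first map is injective and has closed range. By the open mapping theorem there is a constant $C$ such that $\|f\|_p\leq C\|df\|_p$ for all $f\in\ell^pC^0(X)$, and such that every $\beta\in\ell^pC^1(X)$ satisfies $\|\beta-df\|_p\leq C\|d\beta\|_p$ for some $f\in\ell^pC^0(X)$. The first inequality shows that $G$ is non-amenable. If $\delta h$ is finite, exactness shows that the indicator function $1_h$ differs from a constant by an $\ell^p$ function. So $h$ or its complement is finite, and $G$ is $1$-ended.

Suppose that $G$ is not semistable. Given $\varepsilon>0$, take $P\subset W=\delta h$ as in Theorem \ref{measure}. Let $\beta$ be the integral cochain which equals $d1_h$ on $P$ and vanishes elsewhere. Then $\|d\beta\|_p^p=|\delta P|\leq\varepsilon|P|$. Choose $f$ as above, and round its values to nearest integers to get a finitely supported function $f_0$. Since $\beta$ is integral, the function $u=|f-f_0|=\operatorname{dist}(f,\Z)$ satisfies $|du|\leq|\beta-df|$ on each edge. Hence $\|f-f_0\|_p\leq C\|\beta-df\|_p$, and so
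\[
\|\beta-df_0\|_p^p\leq C'\varepsilon|P|,
\]
with $C'$ independent of $\varepsilon$. Let $F$ be the finite set on which $f_0$ is odd. Reducing mod $2$, we get $|P+\delta F|\leq C'\varepsilon|P|$. Therefore $|\delta F\cap W|\geq(1-C'\varepsilon)|P|$ and $|\delta F|\leq(1+C'\varepsilon)|P|$. This contradicts (\ref{minimal}) once $C'\varepsilon<\frac13$.
\end{proof}

\section{The case of cusp-free groups}

\begin{theorem}\label{main}
Let $G$ be a finitely presented cusp-free group.
\begin{enumerate}[(a)]
\item If $G$ is $1$-ended and does not split over a $2$-ended subgroup, then $G$ is semistable at infinity.
\item If $G$ has a finite index subgroup with no element of order two, then $G$ is semistable at each end.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{examples}
A finitely presented group is semistable at each end if it is a subgroup of a virtually torsion-free hyperbolic group, or if it is the fundamental group of a complete Riemannian manifold of pinched negative curvature and has no parabolic elements.
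\end{corollary}

The three parts of the next corollary follow from Theorem \ref{main} together with \cite{GM}, \cite[Prop.~2.9]{CLQR} and \cite[Thm.~5.1]{CLQR}, respectively. Recall that $G$ is \emph{properly $3$-realizable} if $X$ can be chosen proper homotopy equivalent to a $3$-manifold. Part (c) confirms, for the groups in question, the conjecture of Funar, Lasheras and Repov\v{s} \cite{FLR} that such groups are semistable and pro-(finitely generated free) at infinity.

\begin{corollary}
Let $G$ and $H$ be groups as in Theorem \ref{main}(a) or (b).
\begin{enumerate}[(a)]
\item The group $H^2(G;\Z G)$ is free abelian.
\item If $G$ and $H$ are $1$-ended, they are proper $2$-equivalent exactly when their fundamental pro-groups are pro-isomorphic.
\item If $G$ is $1$-ended and properly $3$-realizable, it is proper $2$-equivalent to $\Z^3$, $\Z^2$ or $\F_2\times\Z$, where $\F_2$ is free of rank two.
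\end{enumerate}
\end{corollary}

The rest of the section proves Theorem \ref{main}. We first collect some standard facts about a cusp-free group $G$ (see \cite{Tuk}). It acts on $\partial Z$ as a convergence group: every sequence of distinct elements has a subsequence which converges to a constant $\alpha\in\partial Z$, locally uniformly away from some point $\omega\in\partial Z$. An infinite subgroup either contains $\F_2$ or preserves a set of one or two boundary points. By Definition \ref{cuspfree}(b),
\begin{equation}\label{tits}
\text{every subgroup of $G$ is finite, is $2$-ended, or contains $\F_2$.}
\end{equation}
In particular, ascending chains of finite or $2$-ended subgroups stabilize, and $G$ is non-amenable if it is $1$-ended. Hyperbolic graphs of bounded degree have finite asymptotic dimension \cite{Roe}. A finitely generated cusp-free group embeds coarsely in such a graph, and so has property A \cite{HiR}.

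\emph{Until the end of \S\ref{oneended}, $G$ is finitely presented, cusp-free, $1$-ended and not semistable at infinity, and $\mu$ is the measure constructed in the proof of Theorem \ref{measure}.} Our aim is to show that $G$ splits over a $2$-ended subgroup.

\subsection{The limit set of a wall}

Fix an equivariant map from the set of edges of $X$ to $Z$. Adjacent edges have images a bounded distance apart, and the number of edges mapped into a ball is bounded in terms of its radius. The \emph{limit set} of a wall is the set of accumulation points of its image in $\partial Z$. It is non-empty when the wall is infinite.

The next lemma is a weak form of a lemma of Benjamini and Schramm \cite{BS}, in the hyperbolic version due to Hutchcroft \cite{Hut}. We include a direct proof.

\begin{lemma}\label{limitset}
Almost every wall has a finite limit set.
\end{lemma}

\begin{proof}
Map the edges of $X$ to the vertices of a graph $\mathcal G$ of bounded degree, through a quasi-isometry $Z\lga\mathcal G$. Write $(y\cdot z)_x$ for the Gromov product in $\mathcal G$. Choose an integer $\theta$ such that $(y\cdot z)_x\geq\min\{(y\cdot w)_x,(w\cdot z)_x\}-\theta$ for all $w,x,y,z$, and such that geodesics from $x$ to $y$ and to $z$ stay $\theta$-close up to time $(y\cdot z)_x$. Let $b$ bound the number of vertices in a $\theta$-ball.

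Fix a vertex $o$ and a spanning tree of $\mathcal G$, rooted at $o$, whose paths from $o$ are geodesics. The \emph{level} of a vertex is its distance from $o$. Let $\Omega_n$ be the image of $\delta A_n$ in $X$. The \emph{weight} of a vertex of $\mathcal G$ is the number of elements of $\Omega_n$ mapped to it or to its descendants. An \emph{$M$-fork} is a vertex with two children of weight at least $M$. The vertices of weight at least $M$ form a finite rooted tree with at most $|\Omega_n|/M$ leaves. Hence there are at most $\kappa_n/M$ $M$-forks.

Suppose that, with positive $\nu$-probability, $W$ has at least $b+2$ limit points. Quasi-isometries of hyperbolic spaces preserve Gromov products up to multiplicative and additive constants. So there are an integer $a$ and a number $q>0$ with the following property. For every $M$ and all large $n$, at least $q\kappa_n$ roots admit sets $\Omega^1,\dots,\Omega^{b+2}\subset\Omega_n$, each with $bM$ elements, such that
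\[
\begin{aligned}
(y\cdot y')_x&\leq a &&\text{for $y,y'$ in different sets},\\
(y\cdot y')_x&\geq3a+2\theta+1 &&\text{for $y,y'$ in the same set}.
\end{aligned}
\]
Here $x\in\mathcal G$ is the image of the root, and edges are identified with their images.

At most one of the sets contains a point $y$ with $(o\cdot y)_x>a+\theta$. Keep $b+1$ sets which contain no such point, and let $L$ be the level of $x$. We have
\[
(x\cdot y)_o=L-(o\cdot y)_x,\qquad
(y\cdot y')_o=L+(y\cdot y')_x-(o\cdot y)_x-(o\cdot y')_x.
\]
Thus $(y\cdot y')_o$ is at least $L+a+1$ within a set, and at most $L+a$ between different sets. The ancestors at level $L+a+1$ of the elements of $\Omega^i$ therefore lie in a $\theta$-ball. One of them, $v_i$, has weight at least $M$, and the $v_i$ are distinct.

On the other hand, $(x\cdot y)_o\geq L-a-\theta$. So the ancestors of all the $v_i$ at level $\max\{0,L-a-\theta\}$ lie within $\theta$ of the ancestor of $x$ at that level. Two of them coincide. Hence there is an $M$-fork within $3a+3\theta+1$ of $x$.

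By Proposition \ref{minimizer}(a), the number of roots mapped within this distance of a given vertex is bounded by a constant $C$ independent of $M$ and $n$. We obtain $q\leq C/M$ for all $M$, a contradiction.
\end{proof}

\subsection{The $2$-ended case}

We use the algebraic annulus theorem of Dunwoody and Swenson \cite{DS}. It says that if a $1$-ended finitely generated group has a $2$-ended subgroup whose coset graph has more than one end, then the group splits over a $2$-ended subgroup or is virtually a surface group.

\begin{proposition}\label{twoends}
If the $2$-ended walls have positive measure, then $G$ splits over a $2$-ended subgroup.
\end{proposition}

\begin{proof}
A \emph{neck} of a $2$-ended wall $W$ is a finite $2$-cochain of the form $\delta W^+$, where $W^+\subset W$ and both $W^+$ and $W-W^+$ are infinite. Necks exist, and they are non-empty since $W$ is connected. There are countably many finite cochains, so some $c$ is a neck of each wall in a set of positive measure. Apply Lemma \ref{marker} to the set of edges of $W$ which lie in a triangle of some neck of the form $gc$. We obtain a minimal $2$-ended wall $W$ with a neck $c=\delta W^+$, such that $gc$ is also a neck of $W$ for infinitely many $g\in G$.

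For each such $g$, write $gc=\delta W_g^+$, where $W_g^+$ contains the same end as $W^+$. Then $P_g=W^++W_g^+$ is a finite subset of $W$, and
\[
\delta P_g=c+gc.
\]
We claim that the sizes $|P_g|$ are unbounded. Otherwise, for $gc$ far from $c$, the union $P'$ of the components of $P_g$ which meet triangles of $c$ would satisfy $\delta P'=c$. Then $W^++P'$ would be a non-empty proper union of components of $W$, which is impossible.

Next we show that the class of $c$ in $H^2_c(X;\Z/2)$ is non-zero. If $c=\delta u$ with $u$ finite, then $P_g+u+gu=\delta F$ for a finite set $F$. Hence $|\delta F\cap W|\geq|P_g|-2|u|$ and $|\delta F|\leq|P_g|+2|u|$. This contradicts (\ref{minimal}) when $|P_g|>6|u|$.

The stabilizer of this class is infinite. By (\ref{tits}), it contains an element $z$ of infinite order. Write $c+zc=\delta P$ with $P$ finite. The locally finite sum $\sum_{i\in\Z}z^iP$ is a cocycle, and so equals $\delta h$ for a set of vertices $h$. The element $z$ preserves $h$ or exchanges it with its complement. After replacing $z$ by $z^2$ and $P$ by $P+zP$, we may assume that $zh=h$.

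Suppose that $h$ or its complement consists of finitely many $\langle z\rangle$-orbits, and let $F$ be a set of representatives for them. Then $\sum_iz^i(P+\delta F)=0$, so $P+\delta F=u+zu$ for a finite cochain $u$. Taking coboundaries shows that the finite cochain $c+\delta u$ is $z$-invariant. It is therefore zero, contrary to the previous paragraphs.

Thus the image of $h$ in $\langle z\rangle\backslash X$ is infinite, with infinite complement and finite coboundary. So this quotient has more than one end. Virtual surface groups are semistable at infinity, and hence the algebraic annulus theorem gives the splitting.
\end{proof}

\subsection{The $1$-ended case}\label{oneended}

Assume now that almost every wall is $1$-ended. An infinite wall whose limit set is finite and has at least two points has at least two ends. Indeed, choose disjoint closed neighborhoods of the limit points in $Z\cup\partial Z$. Outside a finite set, every edge of the wall maps into one of them, and adjacent edges map into the same one.

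By Lemma \ref{limitset}, we may therefore restrict $\mu$ to the invariant set $\mathcal W$ of minimal $1$-ended walls which have an anchor on each side and a single limit point $\xi(W)$. Its complement has measure zero. The map $\xi:\mathcal W\lga\partial Z$ is Borel and equivariant.

\begin{lemma}\label{atoms}
For every $\eta\in\partial Z$, the set $\xi^{-1}(\eta)$ has measure zero.
\end{lemma}

\begin{proof}
Let $G_\eta$ be the stabilizer of $\eta$. If it is infinite, it fixes a second point $\eta'\in\partial Z$. It then has a homomorphism $\ell:G_\eta\lga\Z$ with finite kernel such that orbit points converge to $\eta'$ as $\ell\to-\infty$. If $G_\eta$ is finite, put $\ell=0$.

Fix an edge $e$. When the set
\[
\Sigma(W)=\{g\in G: ge\in W,\ g\eta=\xi(W)\}
\]
is non-empty, it lies in a single coset $g_0G_\eta$. The function $g\mapsto\ell(g_0^{-1}g)$ is bounded below on $\Sigma(W)$, since otherwise $g_0\eta'$ would be a second limit point of $W$. The elements at which it is least form a finite non-empty set which does not depend on $g_0$. The corresponding edges $ge$ form an equivariant finite subset of $W$. By Lemma \ref{marker}, $\Sigma(W)$ is almost always empty. In particular, the walls with $e\in W$ and $\xi(W)=\eta$ have measure zero, for every $e$.
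\end{proof}

\begin{lemma}\label{mixing}
Let $\mathcal E\subset\mathcal W$ have finite positive measure. Then $\mu(\mathcal E\cap g\mathcal E)$ tends to zero as $g$ leaves finite subsets of $G$, but it is positive for infinitely many $g$.
\end{lemma}

\begin{proof}
Let $g_i$ be distinct elements converging to $\alpha$ away from $\omega$, and let $\varepsilon>0$. By Lemma \ref{atoms}, there are neighborhoods $V_\alpha$ and $V_\omega$ of these points whose preimages under $\xi$ meet $\mathcal E$ in measure less than $\varepsilon$. For large $i$,
\[
\mathcal E\cap g_i\mathcal E\subset\bigl(\mathcal E\cap\xi^{-1}(V_\alpha)\bigr)\cup g_i\bigl(\mathcal E\cap\xi^{-1}(V_\omega)\bigr).
\]
Together with the convergence property, this gives the first assertion.

For the second, we may assume that all walls of $\mathcal E$ contain a fixed edge $e$. By Lemma \ref{marker}, the set $\{ge:W\in g\mathcal E\}$ is infinite for almost every $W\in\mathcal E$. This would be impossible if all but finitely many of the sets $\mathcal E\cap g\mathcal E$ had measure zero.
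\end{proof}

Let $W,W'\in\mathcal W$ have different limit points. Then $W\cap W'$ is finite. All vertices of a component of $W-W'$ lie on the same side of $W'$. Since $W$ is $1$-ended, exactly one side of $W'$ contains both endpoints of all but finitely many edges of $W$. We say that $W$ \emph{lies almost in} this side.

\begin{lemma}\label{facing}
Let $W,W'\in\mathcal W$ have different limit points. Let $h$ be the side of $W$ in which $W'$ does not almost lie, and let $h'$ be the side of $W'$ in which $W$ does not almost lie. Then $h\cap h'$ is finite and contains no anchor of either wall.
\end{lemma}

\begin{proof}
An edge of $\delta(h\cap h')$ is an edge of $W$ with an endpoint in $h'$, or an edge of $W'$ with an endpoint in $h$. There are finitely many of these. The complement of $h\cap h'$ is infinite and $X$ is $1$-ended, so $h\cap h'$ is finite. Now apply Lemma \ref{corner}.
\end{proof}

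We say that $W$ \emph{separates} $W_1$ from $W_2$ if $\xi(W)\notin\{\xi(W_1),\xi(W_2)\}$ and the walls $W_1$ and $W_2$ lie almost in opposite sides of $W$. Let $\mathcal E(W_1,W_2)\subset\mathcal W$ be the set of such $W$.

\begin{lemma}\label{interval}
The measure of $\mathcal E(W_1,W_2)$ is finite for all $W_1,W_2\in\mathcal W$, and it is positive for some pair.
\end{lemma}

\begin{proof}
Choose an anchor on each side of $W_1$ and on each side of $W_2$. Let $W\in\mathcal E(W_1,W_2)$. By Lemma \ref{facing}, the side of $W$ in which $W_i$ almost lies contains one of the two chosen anchors of $W_i$. Hence $W$ contains an edge of a fixed finite connected subgraph through the four anchors. Finiteness follows from Theorem \ref{measure}(a).

For the second assertion, choose vertices $x$ and $y$ such that the set $\mathcal A$ of walls having $x$ and $y$ as anchors on opposite sides has positive measure. Let $W,W'\in\mathcal A$ have different limit points. The set $h\cap h'$ of Lemma \ref{facing} contains neither $x$ nor $y$. So, after possibly exchanging the two walls, $W$ lies almost in the side of $W'$ containing $x$, and $W'$ lies almost in the side of $W$ containing $y$. Write $W\prec W'$ in this case.

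Any three walls of $\mathcal A$ with distinct limit points can be labelled so that $W_1\prec W\prec W_2$, since any two of them are related by $\prec$. Then $W$ separates $W_1$ from $W_2$. By Lemma \ref{atoms}, such triples have positive product measure. Fubini's theorem gives the required pair.
\end{proof}

We can now produce an $\R$-tree. We use the following case of a theorem of Bestvina and Feighn \cite[Thm.~9.5]{BF}. Suppose that a finitely presented group acts non-trivially and minimally by isometries on an $\R$-tree, and that the pointwise stabilizers of non-degenerate arcs are finite and satisfy the ascending chain condition. Then either the tree is a line, or the group splits over a finite or $2$-ended subgroup.

\begin{proposition}\label{oneend}
If almost every wall is $1$-ended, then $G$ splits over a $2$-ended subgroup.
\end{proposition}

\begin{proof}
Choose $W_1$ and $W_2$ with $\mu(\mathcal E(W_1,W_2))>0$, and let $I=GW_1\cup GW_2$. This set is countable. By Lemma \ref{atoms}, almost every wall has limit point outside $\xi(I)$. Such a wall partitions $I$ into two parts, according to the side in which each element almost lies. By Lemma \ref{interval},
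\[
D(u,v)=\mu(\mathcal E(u,v))
\]
is a finite $G$-invariant pseudometric on $I$.

For $u,v,u',v'\in I$, let $m(uv|u'v')$ be the measure of the set of walls which put $u,v$ in one part and $u',v'$ in the other. At most one of the three numbers
\[
m(uv|u'v'),\qquad m(uu'|vv'),\qquad m(uv'|vu')
\]
is positive. Otherwise, by Lemma \ref{atoms}, two different pairings would be realized by walls with different limit points. Each of the four intersections of their sides would then contain almost all of an infinite wall, contrary to Lemma \ref{facing}.

Let $m_0$ be the measure of the set of walls which separate one of the four elements from the other three. Then
\[
D(u,v)+D(u',v')=m_0+2m(uu'|vv')+2m(uv'|vu'),
\]
and similarly for the other two pairings. So $D$ satisfies the four-point condition. Hence there are an $\R$-tree $T$, an isometric action of $G$ on $T$, and an equivariant distance-preserving map $I\lga T$ whose image spans $T$ (see \cite{Chi}). Moreover,
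\begin{equation}\label{overlap}
\operatorname{length}\bigl([u,v]\cap[u',v']\bigr)=\mu\bigl(\mathcal E(u,v)\cap\mathcal E(u',v')\bigr),
\end{equation}
because both sides equal $\frac12|D(u,v')+D(v,u')-D(u,u')-D(v,v')|$.

Every non-degenerate arc of $T$ has a non-degenerate subarc lying in some segment $[u,v]$ with $u,v\in I$. By (\ref{overlap}) and the first part of Lemma \ref{mixing}, its pointwise stabilizer is finite. These stabilizers satisfy the ascending chain condition, by (\ref{tits}). In particular, the stabilizer of a germ of arcs issuing from a point is finite.

Suppose that $G$ fixes a point $w\in T$. By (\ref{overlap}) and the second part of Lemma \ref{mixing}, the segment $[W_1,W_2]$ shares a non-degenerate arc with $g[W_1,W_2]$ for infinitely many $g$. This segment is contained in $[w,W_1]\cup[w,W_2]$. So each such $g$ maps the germ at $w$ of some non-degenerate $[w,W_i]$ to the germ at $w$ of some non-degenerate $[w,W_j]$. Only finitely many elements do this, a contradiction.

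Thus $G$ has no global fixed point. Being finitely generated, it acts non-trivially on a minimal subtree. This subtree is not a line, since $G$ contains $\F_2$ and arc stabilizers are finite. As $G$ is $1$-ended, the theorem of Bestvina and Feighn gives a splitting over a $2$-ended subgroup.
\end{proof}

\subsection{Conclusion of the proof}

We need two more known results. Recall that a group is \emph{slender} if all its subgroups are finitely generated.
\begin{enumerate}[(i)]
\item (Mihalik and Tschantz \cite{MT}.) Consider a finite graph of groups whose edge groups are finitely generated and whose vertex groups are finitely presented and semistable at each end. Its fundamental group is semistable at each end.
\item (Louder and Touikan \cite{LT}.) Let $G$ be a finitely presented group in which ascending chains of slender subgroups stabilize and no slender subgroup maps onto the infinite dihedral group. Then the slender JSJ hierarchy of $G$ is finite.
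\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) follows from Theorem \ref{measure}(c) and Propositions \ref{twoends} and \ref{oneend}.

For (b), we may assume that $G$ has no element of order two, since a finite index subgroup acts freely and cocompactly on the same complex $X$. By (\ref{tits}), the slender subgroups of $G$ are finite or $2$-ended, and they satisfy the ascending chain condition. A surjection from a $2$-ended group onto the infinite dihedral group has finite kernel, so the preimage of a subgroup of order two is a finite group of even order. Hence no slender subgroup of $G$ has such a quotient, and (ii) applies.

Thus $G$ can be built in finitely many steps, each of which forms a finite graph of groups with finite or $2$-ended edge groups. Each of the initial groups is finite, is $2$-ended, is virtually a surface group, or is $1$-ended with no splitting over a $2$-ended subgroup. All the groups which occur are cusp-free, being subgroups of $G$. They are also finitely presented, since this property passes to the vertex groups of a finite graph of groups with finitely presented edge groups.

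The initial groups of the first three kinds are semistable at each end, and those of the fourth kind are so by part (a). Repeated application of (i) completes the proof.
\end{proof}

\begin{remark}
For $G$ itself hyperbolic and virtually without $2$-torsion, this gives a proof of semistability which does not use the local connectivity of $\partial G$. Hyperbolic geometry is essential in \S\ref{oneended}, where it ensures that almost every two walls meet in a finite set. In a general group with property A, two $1$-ended walls may meet in an infinite set, as two planes do in $\Z^3$. We do not know how to treat that case.
\end{remark}

\end{document}
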